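\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
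\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Oinf}{O(N^{-\infty})}

\begin{document}

\title[Fractal Weyl law for open baker's maps]
{The fractal Weyl law for open baker's maps with a large base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_N$ be the $N\times N$ quantization of the open baker's map with base $M$
and $m$ letters, and let $\delta=\log m/\log M$. The fractal Weyl conjecture
predicts that $B_N$ has of order $N^\delta$ eigenvalues outside a small fixed
disc. The upper bound is known. We prove the matching lower bound, for all
large $N$, when the letters are not clustered and $M$ is large. For fixed $m$
this covers a proportion of the alphabets that tends to one with $M$. For
arithmetic progressions with $m\le M/50$ we count the eigenvalues exactly along
a sequence of sizes $N$; the resulting exponents $\delta$ are dense in $(0,1)$.
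We also prove the fractal Weyl law for the zeta functions of a class of
expanding semiflows.
\end{abstract}

\maketitle

\section{Introduction}

Fix a base $M\ge4$ and an alphabet $\cA\subset\{1,\dots,M-2\}$ with $m\ge2$
letters. Put
\[
\gamma_a(x):=\frac{x+a}{M},\qquad \Omega:=\bigcup_{a\in\cA}\gamma_a([0,1]).
\]
The \emph{open baker's map} sends $(x,\xi)\in(0,1)^2$ to $(Mx-a,\gamma_a(\xi))$
if $x\in\gamma_a((0,1))$ for some $a\in\cA$. All other points escape. Its
trapped set is $\cC\times\cC$, where $\cC=\bigcup_{a\in\cA}\gamma_a(\cC)$ is a
Cantor set of dimension
\[
\delta:=\frac{\log m}{\log M}.
\]
Write $e(y):=e^{2\pi iy}$ and let $\cF_N:=N^{-1/2}(e(-jl/N))_{j,l=0}^{N-1}$.
For $N=KM$ the \emph{open quantum baker's map} is the matrix
\begin{equation}\label{eq:BN}
B_N:=\cF_N^*\,\diag\big({\bf 1}_{\{a\in\cA\}}\,\chi_K\cF_K\chi_K\big)_{a=0}^{M-1},
\qquad \chi_K:=\diag(\chi(l/K))_{l=0}^{K-1}.
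\end{equation}
This is the quantization of Balazs and Voros \cite{BV}, opened as in \cite{NZ},
with the smooth cutoff of Dyatlov and Jin \cite{DJ}. Throughout we require the
following of the cutoff.

\begin{assumption}\label{ass:chi}
$\chi\in C_c^\infty((0,1);[0,1])$ does not depend on $N$, and $\chi=1$ on
$\Omega$.
\end{assumption}

The eigenvalues of $B_N$ are a standard model for the resonances of a chaotic
scattering system. Let $\cN_N(r)$ be the number of those of modulus at least
$r$. (Eigenvalues and zeros are always counted with algebraic multiplicity.)
The \emph{fractal Weyl conjecture} \cite{LSZ,NZ}, see also \cite{N,Z}, asserts
that the dimension of the trapped set governs the number of long-lived
resonances. For $B_N$ it says that $\cN_N(r)$ is of order $N^\delta$ for small
$r>0$. Upper bounds of this type go back to Sj\"ostrand \cite{S} and are known
in great generality. As far as we know, a matching lower bound with a
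non-integer exponent has been proved only for the Walsh model of \cite{NZ}, in
which the Fourier transform is replaced by the Walsh transform. Whether the
fractal upper bound is attained by any ordinary quantization of an open chaotic
map has remained open. We show that it is.

Let $\Delta:=\max\cA-\min\cA$. Call $\cA$ \emph{$\eta$-spread} if
$|a-a'|\ge\eta\Delta$ for all distinct $a,a'\in\cA$.

\begin{theorem}\label{thm:main}
For every $m\ge2$ and $\eta>0$ there is $M_0$ with the following property. Let
$M\ge M_0$ and let $\cA$ be an $\eta$-spread alphabet with $m$ letters. Then for
every sufficiently small $r>0$ there is $C<\infty$ such that
\[
C^{-1}N^\delta\le\cN_N(r)\le CN^\delta
\]
for all sufficiently large multiples $N$ of $M$.
\end{theorem}

\begin{remark}
Every two-letter alphabet is $1$-spread. In general, a union bound over pairs
shows that at most a fraction $m^2\eta$ of the $m$-letter alphabets fail to be
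$\eta$-spread. So for fixed $m$ the conjecture holds for a proportion of the
alphabets that tends to one as $M\to\infty$. The two-sided bound cannot be
improved to an asymptotic $\cN_N(r)\sim c(r)N^\delta$ for all $r$; see Remark
\ref{rem:nolimit}.
\end{remark}

In Theorem \ref{thm:main} the dimension $\delta$ is small. The next result has
explicit constants and allows $\delta$ close to one, for special sizes $N$.

\begin{theorem}\label{thm:band}
Let $\cA$ be an arithmetic progression with difference $q$ and $m\le M/50$
terms, and put $\kappa:=\frac72\sqrt{m/M}<\frac12$. Let $N_k$ be multiples of
$M$ with $mq^2N_k/M^{k+1}\to1$. Then, for all large $k$, exactly $m^k$
eigenvalues of $B_{N_k}$ lie in the annulus
\[
(1-\kappa)\sqrt{m/M}<|\lambda|<(1+\kappa)\sqrt{m/M},
\]
and all the others satisfy $|\lambda|<\kappa\sqrt{m/M}$.
\end{theorem}

For example, if $M=mq^2$ with $q\ge8$, one can take $N_k=M^k$, and the annulus
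then contains exactly $N_k^\delta$ eigenvalues. The dimensions
$\log m/\log(mq^2)$ of these examples are dense in $(0,1)$.

Both theorems come from the study of transfer operators, which are of interest
in their own right. Let $\D$ be the open unit disc.

\begin{dfn}\label{dfn:family}
A \emph{family} consists of a number $\vep\in(0,\frac14]$, a set
$P\subset[-\frac12,\frac12]$ of $m\ge2$ points, and functions $\phi_\alpha$,
$\alpha\in P$, holomorphic near $\overline\D$ and real on $[-1,1]$. Put
$g_\alpha(X):=\vep(X+\alpha)$, $\delta:=\log m/\log(1/\vep)$, and
\[
\cL_tf(X):=\sum_{\alpha\in P}e^{it\phi_\alpha(X)}f(g_\alpha(X)),\qquad t\in\C,
\]
acting on the Hardy space $H^2(\D)$. The family is \emph{$\eta$-regular} if the
points of $P$ are $\eta$-separated and, for each $X\in[-\vep,\vep]$, the slopes
$\phi_\alpha'(X)$, $\alpha\in P$, lie in $[-\frac12,\frac12]$ and are
$\eta$-separated.
\end{dfn}

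For a large constant $\tau$, consider the suspension, with roof
$\tau+\phi_\alpha$, of the expanding map whose inverse branches are the
$g_\alpha$. Its Ruelle resonances are the zeros of the entire function
\begin{equation}\label{eq:zeta}
Z(s):=\det(1-e^{-s\tau}\cL_{is})
=\prod_{p}\prod_{j\ge0}\big(1-\vep^{j|p|}e^{-s\ell_p}\big).
\end{equation}
Here $p$ runs over the primitive closed orbits, $|p|$ is the number of returns
to the base and $\ell_p$ is the length. The product converges for large
$\Re s$, and the identity is Ruelle's trace formula \cite{R}. We write
$A\asymp B$ if $A/B$ is bounded above and below by positive constants.

\begin{theorem}\label{thm:zeta}
For every $m\ge2$ and $\eta>0$ there is $\vep_0>0$ such that the following hold
for every $\eta$-regular family with $m$ points and $\vep\le\vep_0$.
\begin{enumerate}
\item[(a)] For every sufficiently small $r>0$, the number of eigenvalues of
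$\cL_t$ of modulus at least $r$ is $\asymp t^\delta$ as $t\to+\infty$.
\item[(b)] If $\tau$ and then $R$ are large enough, the number of zeros of $Z$
in the disc $|s-it|<R$ is $\asymp|t|^\delta$ as $t\to\pm\infty$.
\end{enumerate}
\end{theorem}

In particular $Z$ has $\asymp T^{1+\delta}$ zeros with $\Re s>-R$ and
$|\Im s|\le T$.

The idea of looking for a dominant minor comes from the work of Basak, Paquette and Zeitouni \cite{BPZ}
on perturbed Toeplitz matrices. They build an auxiliary matrix whose
characteristic polynomial, expanded in minors, has an identifiable dominant
term, and then pass to the matrix of interest by a replacement principle. Our
proof has two analogous steps, but without randomness. Our auxiliary operator is
$\cL_t$, written separately on each piece of diameter about $1/t$ of the Cantor
set.

For a word $w=w_1\cdots w_k\in P^k$ put $g_w:=g_{w_1}\circ\dots\circ g_{w_k}$.
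For $2\vep<\rho\le1$ let $\cH_{k,\rho}:=\ell^2(P^k;H^2(\rho\D))$, where the
functions $(X/\rho)^j$ are orthonormal in $H^2(\rho\D)$. Define $\bL_{t,k}$ on
$\cH_{k,\rho}$ by
\begin{equation}\label{eq:lift}
(\bL_{t,k}F)_{v\beta}(X):=\sum_{\alpha\in P}
e^{it\phi_\alpha(g_{v\beta}(X))}F_{\alpha v}(g_\beta(X)),
\qquad v\in P^{k-1},\ \beta\in P.
\end{equation}

\begin{dfn}
A compact operator $L$ has a \emph{gap of index $d$ at radius $r$, with bound
$C$}, if $\|(\lambda-L)^{-1}\|\le C$ for $|\lambda|=r$, and $L$ has exactly $d$
eigenvalues of modulus greater than $r$.
\end{dfn}

A gap survives a compact perturbation of norm less than $1/C$, with the same
index. Indeed, the resolvent is controlled by a Neumann series, and the Riesz
projection varies continuously along the segment joining the two operators.

\begin{theorem}[Existence of a gap]\label{thm:gap}
For every $m\ge2$ and $\eta>0$ there are $\vep_0,\Theta>0$ and an integer
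$n_\star\ge1$ such that every $\eta$-regular family with $m$ points and
$\vep\le\vep_0$ admits a constant $C$ with the following property. Let $t>0$ be
large and define $k$ by $\Theta\vep<t\vep^k\le\Theta$. Then there are
$r_t\in[C^{-1},C]$ and $n\in\{1,n_\star\}$ such that $\bL_{t,k}$, acting on
$\cH_{k,1}$, has a gap of index $nm^k$, with bound $C$, at every radius in
$[r_t,2r_t]$.
\end{theorem}

To a baker's map we attach the following family and frequency. With
$a_0:=\frac12(\max\cA+\min\cA)$ and $x_0:=a_0/(M-1)$, set
\begin{equation}\label{eq:bakerfamily}
\vep:=\frac1M,\quad P:=\frac{\cA-a_0}{\Delta},\quad
\phi_\alpha(X):=\alpha X+\frac{x_0(a_0+2\Delta\alpha)}{\Delta^2},\quad
t_N:=\frac{2\pi N\Delta^2}{M}.
\end{equation}

\begin{theorem}[Replacement principle]\label{thm:replace}
Fix any $M$, $\cA$ and $\chi$ as above, and $\rho\in(2/M,1]$. Let $N\to\infty$
through multiples of $M$, let $k=k(N)$ satisfy $M^k\asymp N$, and let
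$\bL:=\bL_{t_N,k}$ act on $\cH_{k,\rho}$, for the family
\eqref{eq:bakerfamily}.
\begin{enumerate}
\item[(a)] For every $r>0$ we have $\cN_N(r)=O(N^\delta)$.
\item[(b)] Suppose that $\bL$ has a gap of index $d_N$ at a radius
$r_N\asymp1$, with a bound independent of $N$. Then, for large $N$, the matrix
$B_N$ has no eigenvalue of modulus $r_N/\sqrt M$, and
$\cN_N(r_N/\sqrt M)=d_N$.
\end{enumerate}
\end{theorem}

\subsection{Related results and extensions}
After \cite{S}, fractal upper bounds were proved for Schottky quotients in
\cite{GLZ}, for semiclassical operators in \cite{SZ}, and for open quantum maps
and convex obstacles in \cite{NSZ}. For \eqref{eq:BN} they are due to Dyatlov
and Jin \cite{DJ}, up to a factor $N^{o(1)}$, and to Li \cite{Li}, who removed
this factor. So Theorem \ref{thm:replace}(a) is essentially known. We include
its short proof in order to have it for all multiples of $M$. Upper bounds for
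operators like $\cL_t$ are in \cite{AFW}.

Much less is known from below. For convex co-compact surfaces \cite{GZ} and for
Axiom A flows \cite{JT}, trace formulas give lower bounds in strips that are at
best close to linear in the height $T$. For the surfaces the conjectured order
is $T^{1+\delta}$. The work closest to ours is that of Nonnenmacher and Zworski
\cite{NZ}. They support the conjecture for baker's maps numerically, and they
diagonalize the Walsh model using its tensor product structure. The dominant
block in the proof of Theorem \ref{thm:band} is their matrix, up to a diagonal
unitary factor. Bands as in that theorem were seen numerically in \cite{DJ}.

Several of our tools are borrowed. Cutting a limit set into pieces of size
$1/t$ is the method of \cite{GLZ}. The link between transfer operators and
quantum maps, and bands in their spectra, were developed for closed systems by
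Faure and Tsujii \cite{FT}. For linear phases, $\cL_t$ is the transfer operator
of the Kac--Baker spin chain \cite{May} with imaginary coupling. Lemma
\ref{lem:minor} is a form of the cone criterion for a dominated splitting, and
Lemma \ref{lem:unisolvent} uses the character expansion of Itzykson and Zuber
\cite{IZ}.

We do not prove the conjecture in general. Small bases, strongly clustered
alphabets and the sharp cutoff $\chi={\bf 1}_{[0,1]}$ are not covered. Our
argument also uses that all branches expand at the same rate, so it does not
apply to hyperbolic surfaces or to obstacles.

\subsection*{Outline of the rest of the paper}
Section \ref{sec:outline} describes the ideas informally. Section
\ref{sec:main} derives Theorems \ref{thm:main}, \ref{thm:band} and
\ref{thm:zeta} from Theorems \ref{thm:gap} and \ref{thm:replace}. The latter
two are proved in Sections \ref{sec:gap} and \ref{sec:replace}. Appendix
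\ref{sec:alg} records two identities for Schur polynomials.

\section{Outlines of the proofs of Theorems \ref{thm:gap} and
\ref{thm:replace}}\label{sec:outline}

Expand $\det(1-\zeta\bL_{t,k})$ in principal minors with respect to the
monomial basis. We want to show that on some circle $|\zeta|=1/r$ its winding
number is that of a single term. This term is the minor formed by the monomials
of degree less than $n$ in each of the $m^k$ components.

Take $\phi_\alpha(X)=\alpha X$ and put $\theta:=t\vep^k$. For a fixed middle
word $v$, the operator \eqref{eq:lift} maps the $m$ components $\alpha v$ to the
$m$ components $v\beta$. Up to constants of modulus one it does so by
\[
(F_\alpha)_\alpha\longmapsto
f(y)=\sum_\alpha e^{i\theta\alpha y}F_\alpha(\vep y)\longmapsto
(f(\beta+\cdot))_\beta .
\]
The constants depend wildly on $v$ and $t$, so we only use estimates that do
not see them. When the $F_\alpha$ are polynomials of degree less than $n$, the
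function $f$ is an exponential polynomial. The minor in question is therefore a
product of $m^{k-1}$ determinants, each belonging to a Hermite interpolation
problem for exponential polynomials.

For $P=\{\pm\frac12\}$ and $n=1$ this determinant is $2i\sin(\theta/2)$. It
vanishes for some $\theta$, and by choosing $k$ we can only place $\theta$ in an
interval $(\Theta\vep,\Theta]$. We use $n=1$ when $\theta$ is small, where the
interpolation problem is close to the polynomial one. This choice works only if
$\vep/\theta$ is small, which forces $\Theta$ to be large. On the remaining
compact range of $\theta$ we take $n$ large, and show that the determinant then
has no zeros. In both cases an estimate for an ordinary differential equation
controls the other minors.

For Theorem \ref{thm:replace}, Poisson summation shows that $\sqrt MB_N$ acts
on sampled plane waves as the transfer operator does, up to $\Oinf$. This gives
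approximate intertwiners in both directions, of polynomial norm, whose two
products are powers of order $\log N$ of the two operators. The eigenvalues of
a non-normal matrix can be sensitive even to such errors. The resolvent bound in
the gap is what allows us to compare the two Riesz projections.

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:band} and \ref{thm:zeta}
using Theorems \ref{thm:gap} and \ref{thm:replace}}\label{sec:main}

For a word $w$ of length $j$ put
$\Phi_w:=\sum_{l=1}^j\phi_{w_l}\circ g_{w_{l+1}\cdots w_j}$. Then
$\Phi_{uw}=\Phi_u\circ g_w+\Phi_w$ and
$\cL_t^jf=\sum_{|w|=j}e^{it\Phi_w}f\circ g_w$. Define maps between
$H^2(\rho\D)$ and $\cH_{k,\rho}$ by
\[
\iota f:=(f\circ g_w)_{w\in P^k},\qquad
\varpi F:=\sum_{w\in P^k}e^{it\Phi_w}F_w .
\]
We write $\|\cdot\|_1$ for the trace norm.

\begin{lemma}\label{lem:lift}
Fix a family and $\rho\in(2\vep,1]$, and write $\bL=\bL_{t,k}$.
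\begin{enumerate}
\item[(a)] With $\cL_t$ acting on $H^2(\rho\D)$,
\begin{equation}\label{eq:shift}
\iota\cL_t=\bL\iota,\qquad \varpi\bL=\cL_t\varpi,\qquad
\varpi\iota=\cL_t^k,\qquad \iota\varpi=\bL^k .
\end{equation}
The operators $\cL_t$ and $\bL$ have the same nonzero eigenvalues, and hence the
same Fredholm determinant.
\item[(b)] If $|t|\vep^k\le C_0$ and $|\Im t|\le C_0$, then $\|\bL\|\le C$ and
$\|\bL\|_1\le Cm^k$, with $C$ independent of $t$ and $k$. For $|z|\le1$ the
operator $\bL_{t+z,k}-\bL_{t,k}$ obeys the same bounds with $C|z|$ in place of
$C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first and third identities in \eqref{eq:shift} are immediate. Both sides of
the second send $F$ to
$\sum_{\alpha,v,\beta}e^{it\Phi_{\alpha v\beta}}F_{\alpha v}\circ g_\beta$. The
fourth is the case $j=k$ of
\[
(\bL^jF)_{vw}=\sum_{|u|=j}e^{it\Phi_u\circ g_{vw}}F_{uv}\circ g_w,
\qquad |w|=j,\ |v|=k-j,
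\]
which follows by induction. By \eqref{eq:shift}, $\iota$ and $\varpi$ inject
the generalized eigenspaces of a nonzero eigenvalue into one another. This
proves (a).

For $|X|\le\rho$ and $|w|=k$ we have $|\Im g_w(X)|\le\vep^k$. So the weights in
\eqref{eq:lift} are bounded, and they change by $O(|z|)$ when $t$ is replaced by
$t+z$. Also $g_\beta(\rho\D)\subset\frac34\rho\D$. Consider the subspace, of
dimension $m^k$, on which each $F_w$ is a multiple of $X^j$. There the norm of
$\bL$ is at most $C(3/4)^j$, and that of the difference is at most
$C|z|(3/4)^j$. Summing over $j$ gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The family \eqref{eq:bakerfamily} is $\eta$-regular. Let $M\ge1/\vep_0$ and
apply Theorem \ref{thm:gap} with $t=t_N$. Then $M^k\asymp N$ and
$m^k\asymp N^\delta$. Theorem \ref{thm:replace}(b) gives $\cN_N(r)\ge m^k$ for
$r\le1/(C\sqrt M)$ and large $N$. Theorem \ref{thm:replace}(a) gives the upper
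bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:band}]
Here $\Delta=(m-1)q$ and $P=\{\frac j{m-1}-\frac12:0\le j<m\}$. By hypothesis
$\theta:=t_{N_k}\vep^k$ tends to $\theta_\star:=2\pi(m-1)^2/m$. The matrix
$Q:=(e^{i\theta_\star\alpha\beta})_{\beta,\alpha\in P}$ is $\sqrt m$ times a
unitary matrix. Set
\[
u:=\frac12\sqrt{\frac{\theta_\star}{M-1}}\le\sqrt{\frac{\pi m}{2M}}<0.18,
\qquad \rho:=\frac1{\sqrt{\theta_\star(M-1)}}\in\Big(\frac2M,1\Big],
\]
so that $\theta_\star\rho/2=\vep/(2\rho(1-\vep))=u$.

Since $g_{v\beta}(X)=g_v(0)+\vep^k(X+\beta)$, the operator $\bL$ multiplies the
components $(F_{\alpha v})_\alpha$ by constants of modulus one and then maps
them to the components indexed by $(v\beta)_\beta$ through
\[
(G_\theta F)_\beta(X):=\sum_\alpha e^{i\theta\alpha\beta}e^{i\theta\alpha X}
F_\alpha(\vep X+\vep\beta).
\]
Let $A:=\diag(\alpha)_{\alpha\in P}$, so that $\|A\|\le\frac12$. Taylor
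expansion gives
\[
G_{\theta_\star}=\sum_{p,l\ge0}(A^lQA^p)\otimes
\frac{(i\theta_\star X)^p}{p!}\,D_l,\qquad
D_lf(X):=\frac{\vep^l}{l!}f^{(l)}(\vep X).
\]
The operator $D_l$ maps $(X/\rho)^j$ to
$\binom jl\vep^j\rho^{-l}(X/\rho)^{j-l}$, and
$\binom jl\vep^{j-l}(1-\vep)^l\le1$. Hence $\|D_l\|\le(2u)^l$, and the term
$(p,l)$ has norm at most $\sqrt m\,u^{p+l}/p!$. Moreover $D_0$ is within $\vep$
of the projection $\Pi$ onto the constants. By convexity,
$e^u/(1-u)-1\le2.6u$ for $0\le u\le0.18$. Also $\vep\le0.1\sqrt{m/M}$.
Therefore
\[
m^{-1/2}\|G_{\theta_\star}-Q\otimes\Pi\|\le\vep+\frac{e^u}{1-u}-1
\le3.36\sqrt{m/M}.
\]

As $G_\theta$ is norm continuous in $\theta$, for large $k$ the operator
$\bL/\sqrt m$ is within $3.4\sqrt{m/M}<\kappa$ of the orthogonal direct sum of
a unitary matrix of size $m^k$ and a zero operator. That sum is normal. Its
spectrum is at distance at least $\kappa$ from the circles of radii $\kappa$,
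$1-\kappa$ and $1+\kappa$. So $\bL/\sqrt m$ has gaps at these radii, of indices
$m^k$, $m^k$ and $0$, with a bound independent of $k$. Apply Theorem
\ref{thm:replace}(b) to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeta}]
Take $k$ and $r_t$ from Theorem \ref{thm:gap}, so that $m^k\asymp t^\delta$, and
write $\bL=\bL_{t,k}$. The lower bound in (a) follows from Theorem
\ref{thm:gap} and Lemma \ref{lem:lift}(a). The upper bound holds because the
moduli of the eigenvalues of $\bL$ sum to at most $\|\bL\|_1\le Cm^k$.

For (b), since $Z(\bar s)=\overline{Z(s)}$, it suffices to study
\[
u_t(z):=m^{-k}\log|Z(z-it)|
=m^{-k}\log\big|\det\big(1-e^{-(z-it)\tau}\bL_{t+iz,k}\big)\big|
\]
as $t\to+\infty$. By Lemma \ref{lem:lift}(b), these subharmonic functions are
bounded above on compact sets, uniformly in $t$. By \eqref{eq:zeta} there is
$s_0$ with $|\log|Z(s)||\le1$ for $\Re s\ge s_0$. Jensen's formula, centered at
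$z=s_0$, now gives the upper bound for every $R$.

We next find a point where $u_t$ is bounded below. By Jensen's formula and the
gap at radius $2r_t$, the mean of $\log|\det(1-\bL/\lambda)|$ over
$|\lambda|=r_t$ is at least $m^k\log2$. Fix a point $\lambda$ of this circle at
which the value is at least the mean. Choose $z_t$ with
$e^{(z_t-it)\tau}=\lambda$ and $|z_t|\le(|\log r_t|+\pi)/\tau$. Then
\[
Z(z_t-it)=\det(1-\bL/\lambda)\det(1-E),\qquad
E:=(\lambda-\bL)^{-1}(\bL_{t+iz_t,k}-\bL).
\]
For large $\tau$ we have $\|E\|\le C/\tau$ and $\|E\|_1\le Cm^k/\tau$, with $C$
independent of $\tau$ and $t$. Since $|\log|\det(1-E)||\le2\|E\|_1$ when
$\|E\|\le\frac12$, a large $\tau$ ensures that
\begin{equation}\label{eq:bigpoint}
|z_t|\le\tfrac12,\qquad u_t(z_t)\ge\tfrac12\log2 .
\end{equation}

Let $R>\max(s_0,1)$. Suppose that along some sequence $t\to\infty$ the function
$Z(z-it)$ has $o(m^k)$ zeros in $|z|<R$. A sequence of subharmonic functions
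that is locally bounded above, and does not tend to $-\infty$ locally
uniformly, has a subsequence converging in $L^1_{\rm loc}$
\cite[Theorem 4.1.9]{H}. Such a limit of $u_t$ is harmonic in $|z|<R$, and it
vanishes for $\Re z>s_0$. So it vanishes in the whole disc. The sub-mean value
inequality gives $u_t(z_t)\le\frac4\pi\|u_t\|_{L^1(\D)}\to0$ along the
subsequence, which contradicts \eqref{eq:bigpoint}.
\end{proof}

\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

The first lemma says when one principal minor determines the number of large
eigenvalues. Its hypotheses involve only operator norms, so they are stable
under orthogonal direct sums.

\begin{lemma}[Dominant minor]\label{lem:minor}
Let $L$ be a trace class operator on a Hilbert space, let $\Pi$ be an orthogonal
projection of finite rank $d$, and put $\Pi^\perp:=1-\Pi$. Let $C_1\ge1$ and
$b,\sigma,\vep>0$, with $\sigma\le(4C_1)^{-2}$. Suppose that for all $F$,
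\begin{align}
\|\Pi F\|&\le C_1\big(b^{-1}\|\Pi LF\|+\sigma\|\Pi^\perp F\|\big),
\label{eq:cone1}\\
\|\Pi^\perp LF\|&\le C_1\big(\|\Pi LF\|+\vep b\|\Pi^\perp F\|\big).
\label{eq:cone2}
\end{align}
Then $L$ has a gap of index $d$ at every radius $r\in[4C_1\vep b,\,b/(4C_1)]$,
with bound $4C_1/(r\sqrt\sigma)$.
\end{lemma}

Fix $m$ and $\eta$. Let $\cP$ be the compact set of $\eta$-separated $m$-tuples
in $[-\frac12,\frac12]$. For $\xi\in\cP$, $\theta\ge0$ and $n\ge1$ put
\[
\cD_\theta:=\prod_{j=1}^m\Big(\frac{d}{dy}-i\theta\xi_j\Big)^n .
\]
Call a pair $(n,\Theta)$ \emph{admissible} if the following holds for all
$\xi,\beta\in\cP$ and $\theta\in[0,\Theta]$: no nonzero solution of
$\cD_\theta f=0$ vanishes to order at least $n$ at each of
$\beta_1,\dots,\beta_m$.

\begin{lemma}\label{lem:unisolvent}
There is $\theta_0>0$ such that $(1,\theta_0)$ is admissible. For every
$\Theta>0$ there is $n$ such that $(n,\Theta)$ is admissible.
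\end{lemma}

For $\xi,\beta\in\cP$ define $G$ on $H^2(\D)^m$ by
\begin{equation}\label{eq:G}
(GF)_l(X):=\sum_{j=1}^me^{i\theta\xi_j(X+\beta_l)}F_j(\vep(X+\beta_l)).
\end{equation}
From now on, $\Pi$ keeps the Taylor coefficients of degree less than $n$ in each
component.

\begin{lemma}\label{lem:block}
Let $(n,\Theta)$ be admissible. There is $C_1=C_1(m,\eta,n,\Theta)\ge1$ such
that, if $0<\theta\le\Theta$ and $\sigma:=\vep/\theta\le1/C_1$, then $L=G$
satisfies \eqref{eq:cone1} and \eqref{eq:cone2} with
$b:=\theta^{mn-1}\sigma^{n-1}$.
\end{lemma}

The three lemmas are proved in Sections \ref{sec:minor}--\ref{sec:block}. We
first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take $\theta_0$ from Lemma \ref{lem:unisolvent}, and let $C_1'$ be the constant
of Lemma \ref{lem:block} for $(1,\theta_0)$. Put
$\Theta:=\max\{\theta_0,(4C_1')^2\}$. Choose $n_\star$ so that
$(n_\star,\Theta)$ is admissible, and let $C_1''$ be the corresponding constant.
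Set
\[
\vep_0:=\frac{\min\{1,\theta_0\}}{32\max\{C_1',C_1''\}^2}.
\]
Let $\theta:=t\vep^k\in(\Theta\vep,\Theta]$ and $\sigma:=\vep/\theta$. If
$\theta\le\theta_0$, take $(n,C_1):=(1,C_1')$ and note that $\sigma<1/\Theta$.
Otherwise take $(n,C_1):=(n_\star,C_1'')$ and note that
$\sigma\le\vep_0/\theta_0$. In both cases $\sigma\le(4C_1)^{-2}$, and Lemma
\ref{lem:block} applies.

For $v\in P^{k-1}$ the point $X_v:=g_v(0)$ lies in $[-\vep,\vep]$. Uniformly in
$v$ and $|X|\le1$,
\[
t\phi_\alpha(g_{v\beta}(X))
=t\phi_\alpha(X_v)+\theta\phi_\alpha'(X_v)(X+\beta)+O(\vep^k).
\]
Let $\bL^0$ be obtained from \eqref{eq:lift} by dropping the error term. As in
Lemma \ref{lem:lift}(b), $\bL^0$ is of trace class and
$\|\bL_{t,k}-\bL^0\|=O(\vep^k)$. For each $v$,
\[
\big((\bL^0F)_{v\beta}\big)_{\beta\in P}
=G_v\big(e^{it\phi_\alpha(X_v)}F_{\alpha v}\big)_{\alpha\in P},
\]
where $G_v$ is the operator \eqref{eq:G} with nodes $P$ and frequencies
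$(\phi_\alpha'(X_v))_\alpha\in\cP$. The factors $e^{it\phi_\alpha(X_v)}$ have
modulus one. As $v$ varies, the sets $\{\alpha v:\alpha\in P\}$ partition $P^k$,
and so do the sets $\{v\beta:\beta\in P\}$. Apply Lemma \ref{lem:block} to each
$G_v$ and take the $\ell^2$ norm in $v$. This shows that $\bL^0$ satisfies
\eqref{eq:cone1} and \eqref{eq:cone2} with the same constants, and now $\Pi$ has
rank $nm^k$.

Put $r_t:=4C_1\vep b$. By the choice of $\vep_0$ we have $2r_t\le b/(4C_1)$, so
Lemma \ref{lem:minor} gives a gap for $\bL^0$ at every radius in $[r_t,2r_t]$.
For fixed $\vep$, the numbers $\theta$, $\sigma$ and $b$ stay in a compact
subset of $(0,\infty)$. Thus $r_t\asymp1$, and the resolvent bound is uniform in
$t$. For large $t$ the gaps survive the perturbation of size $O(\vep^k)$.
\end{proof}

\begin{remark}\label{rem:nolimit}
If $\vep$ is small enough, the proof gives a gap of index $m^k$ at the fixed
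radius $r:=(\theta_0/2)^{m-1}/(4C_1')$ for all $\theta\in[\theta_0/2,\theta_0]$.
By Theorem \ref{thm:replace}, $\cN_N(r/\sqrt M)$ then stays equal to $m^k$ while
$N$ grows by a factor $2-o(1)$. So $N^{-\delta}\cN_N(r/\sqrt M)$ has no limit.
\end{remark}

\subsection{The dominant minor}\label{sec:minor}

\begin{proof}[Proof of Lemma \ref{lem:minor}]
Write $L=(L_{jl})_{j,l=1}^2$ in blocks, the first block being the range of
$\Pi$. Taking $F=(x,0)$ in \eqref{eq:cone1} shows that the $d\times d$ matrix
$L_{11}$ is invertible. Let $S:=L_{22}-L_{21}L_{11}^{-1}L_{12}$. Testing
\eqref{eq:cone1} and \eqref{eq:cone2} on $F=(L_{11}^{-1}x,0)$ and on
$F=(-L_{11}^{-1}L_{12}y,y)$ gives
\[
\|L_{11}^{-1}\|\le\frac{C_1}b,\quad \|L_{21}L_{11}^{-1}\|\le C_1,\quad
\|L_{11}^{-1}L_{12}\|\le C_1\sigma,\quad \|S\|\le C_1\vep b .
\]
Multiplying out, one checks that
\begin{equation}\label{eq:factor}
1-\zeta L=
\begin{pmatrix}-\zeta L_{11}&0\\-\zeta L_{21}&1\end{pmatrix}(1-W(\zeta)),
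\qquad
W(\zeta):=\begin{pmatrix}\zeta^{-1}L_{11}^{-1}&-L_{11}^{-1}L_{12}\\
L_{21}L_{11}^{-1}&\zeta S\end{pmatrix}.
\end{equation}
Let $|\zeta|=1/r$ and $\Lambda:=\diag(1,\sqrt\sigma)$. All four blocks of
$\Lambda W\Lambda^{-1}$ have norm at most $\frac14$, so
$\|\Lambda W\Lambda^{-1}\|\le\frac12$. Hence
$\|(1-W)^{-1}\|\le2/\sqrt\sigma$. The first factor in \eqref{eq:factor} has the
inverse
\[
\begin{pmatrix}-\zeta^{-1}L_{11}^{-1}&0\\-L_{21}L_{11}^{-1}&1\end{pmatrix},
\]
of norm at most $2C_1$. This gives the resolvent bound. Taking determinants in
\eqref{eq:factor},
\[
\det(1-\zeta L)=(-\zeta)^d\det L_{11}\cdot\det(1-W(\zeta)).
\]
The functions $\det(1-sW(\zeta))$, $0\le s\le1$, do not vanish on
$|\zeta|=1/r$. So the last factor has winding number zero on that circle, and
$\det(1-\zeta L)$ has exactly $d$ zeros inside it.
\end{proof}

\subsection{Non-vanishing of the dominant minor}\label{sec:nonvanish}

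\begin{proof}[Proof of Lemma \ref{lem:unisolvent}]
A solution of $\cD_\theta f=0$ is determined by its Cauchy data at $0$. The map
from these data to
\[
\mathsf{j}f:=\big(f^{(p)}(\beta_l)/p!\big)_{0\le p<n,\ 1\le l\le m}
\]
is a square matrix that depends continuously on $(\theta,\xi,\beta)$.
Admissibility says that this matrix is invertible. For $\theta=0$ the solutions
are the polynomials of degree less than $mn$, and the matrix is invertible by
Hermite interpolation. The first claim follows by compactness.

For the second claim put $d:=mn$. Let $x,y\in[-1,1]^d$ list the $\xi_j$ and the
$\beta_j$ respectively, each $n$ times, with the mean subtracted. The centering
is harmless: shifting the frequencies multiplies the solutions by an
exponential, and the solution space is translation invariant. By Lemma
\ref{lem:IZ} we must show that
\[
I:=\sum_\mu\omega_\mu\Big(\frac{i\theta}d\Big)^{|\mu|}s_\mu(x)s_\mu(y)\ne0,
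\qquad \omega_\mu:=\prod_{(j,l)\in\mu}\frac{d}{d+l-j}.
\]
The sum is over partitions with at most $d$ rows, and $(j,l)$ is the box in row
$j$ and column $l$.

Let $I_0$ be the same sum with $\omega_\mu$ replaced by $1$. The first power
sums of $x$ and $y$ vanish, and the others have modulus at most $d$. So for
$|z|\le d/2$ the exponent in \eqref{eq:cauchy}, taken with $\zeta=z/d$, has
modulus at most $|z|^2$. The same holds for the pairs $(x,x)$ and $(y,y)$. If
$d\ge12\Theta$, this and the Cauchy--Schwarz inequality give
\[
|I_0|\ge e^{-\Theta^2},\qquad
\sum_\mu\Big(\frac{6\Theta}d\Big)^{|\mu|}|s_\mu(x)s_\mu(y)|\le e^{36\Theta^2}.
\]
Consequently
\[
|I-I_0|\le e^{36\Theta^2}\sup_\mu6^{-|\mu|}|\omega_\mu-1| .
\]
In a column of height $h\le d$, the product of the numbers $d+l-j$ is at least
\[
d(d-1)\cdots(d-h+1)\ge(d!)^{h/d}\ge(d/e)^h .
\]
Thus $0<\omega_\mu\le e^{|\mu|}$. Also $\omega_\mu\to1$ as $d\to\infty$ for each
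fixed $\mu$. So the supremum, which depends only on $d$, tends to zero. Hence
$I\ne0$ for all large $n$, uniformly in $\xi$, $\beta$ and $\theta\le\Theta$.
\end{proof}

\subsection{Bounds on the remaining terms}\label{sec:block}

\begin{proof}[Proof of Lemma \ref{lem:block}]
Constants depend only on $m,\eta,n,\Theta$, and $\|\cdot\|_\infty$ is the
supremum over $|y|\le2$. We claim that every $f$ holomorphic near this disc
satisfies
\begin{equation}\label{eq:apriori}
\|f\|_\infty\le C\big(|\mathsf{j}f|+\|\cD_\theta f\|_\infty\big).
\end{equation}
Let $f_1$ solve $\cD_\theta f_1=\cD_\theta f$ with zero Cauchy data at $0$.
Solving $mn$ first order equations in turn gives
$\|f_1\|_\infty\le C\|\cD_\theta f\|_\infty$. The function $f_0:=f-f_1$ solves
the homogeneous equation. By admissibility and compactness,
$\|f_0\|_\infty\le C|\mathsf{j}f_0|$. By Cauchy's estimates,
$|\mathsf{j}f_0|\le|\mathsf{j}f|+C\|f_1\|_\infty$. This proves
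\eqref{eq:apriori}.

Let $R:=2\Theta+1$, and take $C_1\ge2R$, so that $\sigma R\le\frac12$. Given
$F$, put
\[
h(Y):=\sum_je^{i\xi_jY}F_j(\sigma Y),\qquad f(y):=h(\theta y).
\]
Then $(GF)_l=f(\beta_l+\cdot)$, so that
\[
\|\Pi GF\|=|\mathsf{j}f|,\qquad \|GF\|\le\sqrt m\,\|f\|_\infty .
\]
Split $h=h_0+h_1$ according to $F=\Pi F+\Pi^\perp F$. Then $\cD_1h_0=0$ and
\begin{equation}\label{eq:h1}
\sup_{|Y|\le R}|h_1(Y)|\le C\sigma^n\|\Pi^\perp F\| .
\end{equation}
We have $\cD_\theta f(y)=\theta^{mn}(\cD_1h_1)(\theta y)$ and
$\theta^{mn}\sigma^n=\vep b$. So \eqref{eq:apriori}, \eqref{eq:h1} and Cauchy's
estimates give
\begin{equation}\label{eq:fbound}
\|f\|_\infty\le C\big(\|\Pi GF\|+\vep b\|\Pi^\perp F\|\big).
\end{equation}
This implies \eqref{eq:cone2}.

The functions $Y^pe^{i\xi_jY}$, $p<n$, form a fundamental system for $\cD_1$.
Their Wronskian matrix at $0$ has a uniformly bounded inverse for $\xi\in\cP$.
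The coefficients of $h_0$ in this system are the Taylor coefficients of $\Pi F$,
multiplied by $\sigma^p\ge\sigma^{n-1}$. Since
$h^{(p)}(0)=\theta^{-p}f^{(p)}(0)$, we obtain
\[
\sigma^{n-1}\|\Pi F\|\le C\max_{p<mn}|h_0^{(p)}(0)|
\le C\theta^{1-mn}\|f\|_\infty+C\sigma^n\|\Pi^\perp F\| .
\]
Divide by $\sigma^{n-1}$, insert \eqref{eq:fbound}, and use
$\vep\le\Theta\sigma$. This gives \eqref{eq:cone1}.
\end{proof}

\section{Proof of Theorem \ref{thm:replace}}\label{sec:replace}

In this section constants may depend on all the fixed data, and $\Oinf$ means
$O(N^{-j})$ for every $j$. Let $K=N/M$ and
$\Omega_N:=\{l+aK:0\le l<K,\ a\in\cA\}$. For $u\in\ell^2(\Omega_N)$ define the
entire function
\[
\sI u(x):=\frac1K\sum_{a\in\cA}\sum_{p,l=0}^{K-1}
\chi\Big(\frac pK\Big)\chi\Big(\frac lK\Big)\,
e\Big((p+aK)x-\frac{pl}K\Big)u(l+aK).
\]
For a function $f$ on $\Omega$ put $\sR f:=(f(j/N))_{j\in\Omega_N}$. By
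\eqref{eq:BN}, $T:=\sR\sI$ is the principal submatrix of $\sqrt MB_N$ indexed by
$\Omega_N$. The columns of $B_N$ outside $\Omega_N$ vanish. So $T$ and
$\sqrt MB_N$ have the same nonzero eigenvalues, and $\|T\|\le\sqrt M$.

Let $E_\xi(x):=e(N\xi x)$ and $\cK f(x):=\sum_{a\in\cA}e(Kax)f(\gamma_a(x))$.
Then
\begin{equation}\label{eq:wave}
\cK(\psi E_\xi)=\sum_{a\in\cA}e(K\xi a)\,(\psi\circ\gamma_a)\,E_{\gamma_a(\xi)} .
\end{equation}
We use the coordinate $x=x_0+\Delta X$, and regard functions of $X$ as functions
of $x$. In this coordinate $\gamma_a$ becomes $g_\alpha$, where
$a=a_0+\Delta\alpha$. The interval $[0,1]$ lies in $\{|X|\le1\}$, so $\Omega$
lies in $\{|X|\le\frac32\vep\}\subset\frac34\rho\D$. Taking $\xi=x_0$ in
\eqref{eq:wave} and comparing with \eqref{eq:bakerfamily} gives
\begin{equation}\label{eq:conj}
\cK(E_{x_0}\psi)=E_{x_0}\cL_{t_N}\psi .
\end{equation}

Let $\Omega':=\bigcup_a\gamma_a(\supp\chi)$. This is a compact subset of the
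interior of $\Omega$. By Assumption \ref{ass:chi},
$\gamma_a(\Omega)\subset\Omega'$ for all $a\in\cA$, and in particular
$\cC\subset\Omega'$. Since $M^k\asymp N$, there is $C_0$ such that all the discs
$g_w(\rho\D)$, $|w|=k$, are contained in
\[
\Omega^*:=\Omega\cup\{x\in\C:\operatorname{dist}(x,\cC)\le C_0/N\}.
\]

\begin{lemma}\label{lem:wkb}
Uniformly in $\xi\in\Omega'$ and $\psi\in H^2(\rho\D)$ with $\|\psi\|\le1$,
\[
\sup_{\Omega^*}\big|\sI\sR(\psi E_\xi)-\cK(\psi E_\xi)\big|=\Oinf .
\]
\end{lemma}

\begin{proof}
Fix $a\in\cA$. The function $\psi\circ\gamma_a$ is holomorphic and uniformly
bounded in a fixed neighborhood of $[0,1]$. So
$\varphi:=\chi\cdot(\psi\circ\gamma_a)\in C_c^\infty((0,1))$ has uniformly
bounded derivatives of each order, and
$\hat\varphi(y):=\int\varphi(x)e(-xy)\,dx$ decays rapidly, uniformly. The term
of $\sI\sR(\psi E_\xi)$ indexed by $a$ is $e(K\xi a)E_{\gamma_a(\xi)}H$, where
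\[
H(x):=\sum_{p=0}^{K-1}\chi\Big(\frac pK\Big)c_p\,e((p-K\xi)x),\qquad
c_p:=\frac1K\sum_{l\in\Z}\varphi\Big(\frac lK\Big)
e\Big(-\frac{(p-K\xi)l}K\Big).
\]
All these exponentials are bounded in the strip $|\Im x|\le C_0/N$. By
\eqref{eq:wave} it suffices to show that $H-\psi\circ\gamma_a=\Oinf$ on
$\Omega^*$.

Poisson summation gives $c_p=\sum_{j\in\Z}\hat\varphi(p-K\xi+jK)$. Since
$0\le p<K$ and $1/M\le\xi\le1-1/M$, the terms with $j\ne0$ sum to $\Oinf$. So in
the strip we may replace $H$ by the function $H_1$ in which $c_p$ is replaced by
$\hat\varphi(p-K\xi)$. Each derivative of $H_1$ is uniformly bounded in the
strip. On $[0,1]$ the Fourier series of $\varphi(x)e(K\xi x)$ gives
\[
\varphi(x)=\sum_{p\in\Z}\hat\varphi(p-K\xi)\,e((p-K\xi)x).
\]
Now $\chi=1$ in a fixed neighborhood of $\Omega'$, so this series differs from
$H_1$ only in terms with $|p-K\xi|\ge cK$. Hence every derivative of
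$H_1-\varphi$ is $\Oinf$ on $[0,1]$. As $\varphi=\psi\circ\gamma_a$ on $\Omega$,
the claim holds on $\Omega$.

Finally let $|x-y|\le C_0/N$ with $y\in\cC$. Since $y$ is interior to $\Omega$,
every derivative of the holomorphic function $H_1-\psi\circ\gamma_a$ is $\Oinf$
at $y$. Each derivative is also uniformly bounded on the segment from $y$ to
$x$. Taylor's formula of order $j$ bounds the value at $x$ by $O(N^{-j})$, for
every $j$.
\end{proof}

Put $J:=k+1$ and define
\[
UF:=\sR(E_{x_0}\varpi F),\qquad Vu:=\iota(E_{x_0}^{-1}\sI u).
\]
Thus $U:\cH_{k,\rho}\to\ell^2(\Omega_N)$ and
$V:\ell^2(\Omega_N)\to\cH_{k,\rho}$.

\begin{lemma}\label{lem:intertwine}
We have $\|U\|+\|V\|\le N^C$. Each of the operators
\[
TU-U\bL,\qquad VU-\bL^J,\qquad VT-\bL V,\qquad UV-T^J
\]
has norm $\Oinf$.
\end{lemma}

\begin{proof}
Assume that $k\ge2$. By \eqref{eq:wave} and \eqref{eq:conj},
$E_{x_0}e^{it_N\Phi_w}$ is a constant of modulus one times $E_{\xi_w}$. Here
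$\xi_w$ is the image of $x_0\in[0,1]$ under $k$ of the maps $\gamma_a$, so
$\xi_w\in\Omega'$. Hence $E_{x_0}\varpi F$ is a sum of $m^k=O(N)$ functions
$\psi E_\xi$ with $\xi\in\Omega'$ and $\|\psi\|\le\|F\|$. Likewise, $\sI u$ is a
combination of at most $N$ waves $E_\xi$, with $\xi=\gamma_a(p/K)\in\Omega'$ and
coefficients bounded by $\|u\|$. By \eqref{eq:wave} the same holds for
$\cK^j\sI u$, $j\le k$, with $O(N^2)$ waves. The waves and their reciprocals are
bounded on $\Omega^*$. This gives the bounds on $U$ and $V$.

By Lemma \ref{lem:wkb}, on all these functions we may replace $\sI\sR$ by $\cK$,
with an error on $\Omega^*$ of $\Oinf\|F\|$ or $\Oinf\|u\|$. Denote equality up
to such errors by $\approx$. Using \eqref{eq:conj} and \eqref{eq:shift},
\begin{align*}
TUF&\approx\sR(E_{x_0}\cL_{t_N}\varpi F)=U\bL F,\\
VUF&\approx\iota\cL_{t_N}\varpi F=\bL^JF,\\
VTu&\approx\iota\cL_{t_N}(E_{x_0}^{-1}\sI u)=\bL Vu .
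\end{align*}
Finally $UVu=\sR\cK^k\sI u$, and $T\sR\cK^j\sI u\approx\sR\cK^{j+1}\sI u$ for
$j<k$. Since $\|T\|^k\le M^{k/2}=O(N^{1/2})$, telescoping gives
$UVu\approx T^k\sR\sI u=T^Ju$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:replace}]
We use repeatedly that $J=O(\log N)$, so that the $J$-th power of a constant is
at most $N^C$.

(a) Let $0<r\le1$, and let $d$ be the number of eigenvalues of $T$ of modulus at
least $r$. Put $\varsigma:=r/2$ and $c:=(1+\|U\|)^{-1}$. Equip
$\ell^2(\Omega_N)$ with the Hilbert norm
\[
\|u\|_*^2:=\|Vu\|^2+c^2\sum_{j=0}^{J-1}\varsigma^{2(J-j)}\|T^ju\|^2 .
\]
Then $\|u\|\le N^C\|u\|_*$ and $\|Vu\|\le\|u\|_*$. Lemma \ref{lem:intertwine}
gives
\[
\|VTu\|^2\le\|\bL Vu\|^2+\Oinf\|u\|^2,\qquad
c^2\|T^Ju\|^2\le\|Vu\|^2+\Oinf\|u\|^2 .
\]
Hence $\|Tu\|_*^2\le\|\bL Vu\|^2+2\varsigma^2\|u\|_*^2$ for large $N$. By the
min-max principle, the singular values of $T$ in the new norm satisfy
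$s_j(T)^2\le s_j(\bL)^2+r^2/2$. Weyl's inequality between eigenvalues and
singular values now gives
\[
dr^2\le\sum_{j\le d}s_j(T)^2\le\|\bL\|\,\|\bL\|_1+dr^2/2 .
\]
By Lemma \ref{lem:lift}(b), $d=O(m^k)=O(N^\delta)$.

(b) For $|\lambda|=r_N$ put
\[
\mathcal{R}(\lambda):=\sum_{j=0}^{J-1}\lambda^{-j-1}T^j
+\lambda^{-J}U(\lambda-\bL)^{-1}V .
\]
Then $\|\mathcal{R}(\lambda)\|\le N^C$, and by Lemma \ref{lem:intertwine}
\[
(\lambda-T)\mathcal{R}(\lambda)=1-\lambda^{-J}T^J+\lambda^{-J}UV+\Oinf=1+\Oinf .
\]
So $\lambda$ is not an eigenvalue of $T$, and
$(\lambda-T)^{-1}=\mathcal{R}(\lambda)+\Oinf$.

Let $\Pi_T$ and $\Pi_{\bL}$ be the Riesz projections of $T$ and $\bL$ for the
region $|\lambda|>r_N$. Moving the contour to infinity shows that
\[
Y:=-\frac1{2\pi i}\oint_{|\lambda|=r_N}\lambda^{-J}(\lambda-\bL)^{-1}\,d\lambda
=\big(\bL|_{\operatorname{ran}\Pi_{\bL}}\big)^{-J}\,\Pi_{\bL}.
\]
This operator has norm at most $N^C$ and rank $d_N\le\|\bL\|_1/r_N=O(N)$.
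Integrating the formula for $(\lambda-T)^{-1}$ over the circle gives
$1-\Pi_T=1-UYV+\Oinf$. We take traces and use Lemma \ref{lem:intertwine} once
more:
\[
\tr\Pi_T=\tr(YVU)+\Oinf=\tr(Y\bL^J)+\Oinf=d_N+\Oinf .
\]
Both $\tr\Pi_T=\cN_N(r_N/\sqrt M)$ and $d_N$ are integers, so they agree for
large $N$.
\end{proof}

\appendix
\section{Some algebraic facts}\label{sec:alg}

For a partition $\mu$ with at most $d$ rows, let $s_\mu$ be the Schur polynomial
in $d$ variables, and let $p_j(x):=\sum_lx_l^j$. Cauchy's identity
\cite[Section I.4]{Mac} states that for $x,y\in[-1,1]^d$ and $|\zeta|<1$,
\begin{equation}\label{eq:cauchy}
\sum_\mu\zeta^{|\mu|}s_\mu(x)s_\mu(y)=\prod_{j,l}(1-\zeta x_jy_l)^{-1}
=\exp\sum_{j\ge1}\frac{\zeta^j}{j}\,p_j(x)p_j(y).
\end{equation}
The next lemma is the confluent form of the expansion in \cite{IZ}. It is
applied with $u=i\theta x$.

\begin{lemma}\label{lem:IZ}
Let $u,y\in\C^d$, with repetitions allowed. The equation
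$\prod_{j}(\frac d{dz}-u_j)f=0$ has a nonzero solution that vanishes at
$y_1,\dots,y_d$, counted with multiplicity, if and only if
\[
\sum_\mu\frac{s_\mu(u)s_\mu(y)}{\prod_{(j,l)\in\mu}(d+l-j)}=0 .
\]
\end{lemma}

\begin{proof}
Let $f_j(z)$ be the divided difference of $\upsilon\mapsto e^{\upsilon z}$ at
$u_1,\dots,u_j$. These functions solve the equation, and
$f_j(z)=z^{j-1}/(j-1)!+O(z^j)$, so they form a basis of the solutions. Let
$\Gamma_{jl}$ be the divided difference of $f_j$ at $y_1,\dots,y_l$. A nonzero
solution with the prescribed zeros exists if and only if $\det\Gamma=0$. If the
$u_j$ are distinct and the $y_l$ are distinct, then row and column operations,
followed by the Cauchy--Binet formula for the exponential series, give
\[
\det\Gamma=\frac{\det(e^{u_jy_l})}{\prod_{j<l}(u_l-u_j)(y_l-y_j)}
=\sum_\mu\frac{s_\mu(u)s_\mu(y)}{\prod_{j=1}^d(\mu_j+d-j)!}.
\]
The first and last expressions are entire in $(u,y)$, so they agree everywhere.
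Multiplying by $\prod_j(d-j)!$ gives the stated sum.
\end{proof}

\end{document}
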